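\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\BE}{\mathbb E}
\newcommand{\BI}{\mathbb I}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\BO}{\mathbb O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sI}{\mathsf I}
\newcommand{\sN}{\mathsf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\win}{win}

\title{Mutual Information Determines the Sample Complexity of\\ Differentially Private Gaussian Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

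\begin{document}
\maketitle

\begin{abstract}
We characterize the sample complexity of every statistical task on Gaussian data under $(\eps,\delta)$-differential privacy. Let $\sI(n)$ be the least mutual information that an accurate \emph{non-private} estimator can have with its $n$ samples. We prove that the private sample complexity equals $\min_n\{n+\sI(n)/\eps^2\}$, up to logarithmic factors and an additive $\eps^{-2}$. The mean and covariance may both be unknown, the parameter set and the loss are arbitrary, and nothing in the statement depends on the dimension. The same formula holds for balanced product distributions on the Boolean cube.

The main step converts any estimator that retains $L$ nats about $n$ Gaussian samples into an algorithm that is private on all inputs, has almost the same output distribution, and uses $\tilde O\big(n+(\sqrt{nL}+L)/\eps\big)$ samples. Generic conversions through global stability lose a factor exponential in $L$. Our proof rotates the dataset at random, and extends a sampling theorem of Klartag and Regev to show that no small set of samples then has much influence on the output.
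\end{abstract}

\section{Introduction}\label{sec:intro}

How many additional samples does a statistician need in order to protect the people who supplied them? We study this question for the standard notion of protection, differential privacy.

\begin{defn}[\cite{DMNS06}]
A randomized algorithm $M$ is $(\eps,\delta)$-\emph{differentially private} ($(\eps,\delta)$-DP) if
$\BP[M(x)\in S]\le e^\eps\,\BP[M(x')\in S]+\delta$
for every set of outputs $S$ and every pair of datasets $x,x'$ that differ in one sample.
\end{defn}

The Gaussian family has been the main testing ground. With identity covariance, estimating the mean to error $\alpha$ takes $\tilde\Theta(\frac d{\alpha^2}+\frac d{\alpha\eps})$ samples, and estimating the covariance in relative Frobenius norm takes $\tilde\Theta(\frac{d^2}{\alpha^2}+\frac{d^2}{\alpha\eps})$~\cite{KLSU19,AAK21,KMS22}. Narayanan~\cite{Nar23} proved that estimating the covariance in spectral norm requires $\tilde\Omega(\frac d{\alpha^2}+\frac{d^{3/2}}{\alpha\eps})$ samples, which is tight (see also~\cite{PH24}). So privacy can change even the exponent of the dimension.

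Each such result has two unrelated halves. The lower bound uses fingerprinting~\cite{BUV14}, with a prior and a test statistic chosen for the problem. The upper bound needs an algorithm whose sensitivity is controlled on all datasets, which is often delicate when the covariance is unknown~\cite{BGSUZ21,HKMN23}. The halves keep meeting, but we have had no account of why they do, and no way to predict the answer for the next loss function or structural assumption.

\subsection{This work}

We show that one non-private quantity governs all of these problems.

\begin{defn}\label{def:task}
A \emph{task} consists of a family $\cP$ of distributions on $\BR^d$, a countable output set $\Omega$, and a set $G_P\subseteq\Omega$ of acceptable outputs for each $P\in\cP$. It is \emph{Gaussian} if every $P\in\cP$ is a Gaussian, possibly degenerate. An $n$-sample algorithm $M$ has \emph{error} $\beta$ if $\BP_{X\sim P^n}[M(X)\notin G_P]\le\beta$ for all $P\in\cP$. Let $\sN_\beta(\eps,\delta)$ be the fewest samples used by an $(\eps,\delta)$-DP algorithm with error $\beta$. Define
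\[
\sI_\beta(n)=\inf_M\ \sup_{P\in\cP}\ I_{X\sim P^n}\big(X;M(X)\big),
\qquad
\Lambda_\beta(\eps)=\inf_{n\ge1}\Big\{n+\frac{1+\sI_\beta(n)}{\eps^2}\Big\},
\]
where $M$ ranges over all $n$-sample algorithms with error $\beta$, private or not, and $\inf\emptyset=\infty$.
\end{defn}

This covers estimation, testing and model selection. Countability only means that outputs are finite strings, so real parameters are reported as rationals. Since $P$ is fixed inside the mutual information, $\sI_\beta(n)$ does not charge for learning about the population. It charges only for what is retained about the particular sample, which is known as excess memorization~\cite{BBFST21,FKL25}.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]\label{thm:main-informal}
For every Gaussian task, every $\eps\le1$, and every $\delta$ below a small constant divided by the sample size,
\[
\sN(\eps,\delta)+\frac1{\eps^2}\;=\;\tilde\Theta\Big(\min_n\Big\{n+\frac{1+\sI(n)}{\eps^2}\Big\}\Big).
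\]
The error probabilities on the two sides may differ by an arbitrarily small constant. The hidden factors are logarithms of $1/\delta$ and of the sample size, and do not depend on $d$.
\end{theorem}

Thus, once $n\gg\eps^{-2}$, a Gaussian task can be solved privately with about $n$ samples if and only if it can be solved while retaining about $\eps^2$ nats per sample. The same holds for product distributions on $\{0,1\}^d$ with marginals in $[1/4,3/4]$, up to an additive $O(\log d)$ (Theorem~\ref{thm:product}).

For an illustration, let $I\preceq\Sigma\preceq2I$ and $n\gg d/\alpha^2$. Add symmetric Gaussian noise of size $\Theta(\alpha/\sqrt d)$ to the entries of the empirical covariance. The spectral error is $O(\alpha)$, and each of the $d^2$ entries carries $O(d/(n\alpha^2))$ nats. Balancing $n$ against $d^3/(n\alpha^2\eps^2)$ gives the rate $d^{3/2}/(\alpha\eps)$ of~\cite{Nar23}.

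That privacy limits information is well known. The new direction is the converse, which we prove as a black-box simulation.

\begin{theorem}[Informal, see Theorem~\ref{thm:sim}]\label{thm:sim-informal}
For every $n$-sample algorithm $M$ and every $L\ge1$, there is an $(\eps,\delta)$-DP algorithm using
\[
O(n)+\tilde O\Big(\frac{\sqrt{nL}+L}{\eps}\Big)
\]
samples with the following property. On every Gaussian under which $I(X;M(X))\le L$, the two algorithms have output distributions within total variation distance $0.01$.
\end{theorem}

The hypothesis is an average-case statement about Gaussian inputs. The conclusion is privacy on every input. No bound on the length of the output, the parameters or the condition number is involved.

\paragraph{Implications:}
Section~\ref{sec:apps} derives the following consequences.
\begin{enumerate}
\item On Gaussian tasks, average-case KL privacy within the model is as costly as worst-case differential privacy, up to the losses in Theorem~\ref{thm:main-informal}.
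\item Any task with a unique answer that is solvable with $n$ samples is privately solvable with $O(n)+\tilde O(\sqrt n/\eps)$ samples, however long the answer is. An example is recovering the graph of a Gaussian graphical model.
\item Packing numbers do not determine the cost of approximate privacy, even over convex parameter sets. There is a convex set of means for which pure privacy needs $\Omega(d^{3/2})$ samples and approximate privacy needs $\tilde O(d)$.
\item Evaluating $\sI(n)$ gives both sides of a rate at once. We do this for estimating the squared norms of $k$ means in $\BR^D$, where a term $(kD)^{1/3}/(\alpha\eps)^{2/3}$ appears.
\end{enumerate}

\paragraph{Limitations:}
Our simulation is not computationally efficient, and $\sI(n)$ must still be evaluated for each task. Two restrictions in Theorem~\ref{thm:main-informal} are inherent.

First, the additive term cannot be reduced to $\eps^{-2+c}$. To test $\cN(0,1)$ against $\cN(\alpha,1)$, a test on $O(\alpha^{-2}\log\frac1\eps)$ samples has output entropy at most $\eps^2$, yet privacy requires $\Omega(\frac1{\alpha\eps})$ samples by the usual coupling argument~\cite{KV18}. Now take $\alpha=\eps^{1-c/2}$.

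Second, some assumption on the data is needed. Testing $\mathrm{Ber}(0)$ against $\mathrm{Ber}(\eps^2)$ has $\Lambda=O(\eps^{-2})$, but by the same argument it needs $\Omega(\eps^{-3})$ samples privately. The heavy-tailed lower bound of~\cite{Nar23} also hides the signal in rare samples, and lies outside our theorem.

\subsection{Additional related work}

Information bounds for approximately private algorithms on i.i.d.\ data go back to Rogers, Roth, Smith and Thakkar~\cite{RRST16}; our Lemma~\ref{lem:dp-info} is a version of their result. A recent preprint~\cite{Mem26} derives privacy lower bounds from memorization lower bounds. We show that, for Gaussians, that route loses only logarithms and an additive $\eps^{-2}$. Low-information learners were studied in~\cite{BMNSY18}.

In the other direction, subsample-and-aggregate~\cite{NRS07} combined with correlated sampling privatizes algorithms whose independent runs tend to agree~\cite{BLM20,GKM21,BGH23,AAB26}. It multiplies the sample size by $1/\eps$ and by the inverse of the agreement probability, and an $L$-nat algorithm only guarantees agreement probability $e^{-O(L)}$. Reductions from robustness~\cite{HKMN23,AUZ23} give optimal rates for several problems but are not characterizations: spectral covariance estimation separates the two notions~\cite{Nar23}. Private sample complexity has been characterized for simple hypothesis tests~\cite{CKMSU19} and, at constant $\eps$, for PAC learning~\cite{YDL26}.

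We borrow several tools. Rotations that preserve the sample mean and covariance appear in disclosure limitation~\cite{TFT08}, and resampling from sufficient statistics is used in sample amplification~\cite{AGHSV24} and private multi-sampling~\cite{MYE26}. Exponential clocks are a standard device for channel simulation and coupling~\cite{LE18,AS19}. Our release step follows the distance-to-instability method~\cite{TS13}, with stable subsets as in~\cite{LRSS25}. Lemmas~\ref{lem:two} and~\ref{lem:one} adapt the argument of Klartag and Regev~\cite{KR11} on sampling the sphere by random subspaces. We need other angles and a wider range of parameters, so we give full proofs.

\subsection{Roadmap}

Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelim} collects tools. Section~\ref{sec:delete} proves the main probabilistic estimate. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two directions, which are combined in Section~\ref{sec:char}. Section~\ref{sec:apps} contains the applications.

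\section{Proof Overview}\label{sec:overview}

\paragraph{From information to heavy outputs:}
Suppose $M$ retains $L$ nats. After fixing its coins in a suitable way, $M$ becomes a deterministic function $f$ whose typical output has probability $e^{-O(L)}$. We would like to sample privately from these heavy outputs. Running $f$ on disjoint batches would take exponentially many batches before any output repeats.

\paragraph{Spreading the information:}
Instead we use one dataset $x$ of $N$ samples. An orthogonal mixing of the samples that fixes their sum turns an i.i.d.\ Gaussian dataset into another one. Let $q_x$ be the distribution of $f$ applied to the first $n$ samples after a random mixing. This is an unbiased estimate of the output distribution of $f$, and it depends on $x$ only through the empirical mean and covariance.

We show that, on Gaussian data, deleting a sample changes $q_x(\omega)$, for a heavy $\omega$, by a relative amount of about
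\[\kappa=\frac{\sqrt{nL}+L}{N},\]
with exponential tails. For instance, if $\omega$ is the event that a one-dimensional empirical mean exceeds $\sqrt{L/n}$, then a shift of $1/N$ changes its log-probability by about $\sqrt{nL}/N$. The point is that no event, in any dimension, is much more sensitive. Given the mean and covariance, two samples behave like nearly orthogonal random points on a sphere, and hypercontractivity shows that they are nearly independent. A martingale argument passes from two samples to one sample against $n$ others.

\paragraph{Releasing an output:}
The exponential tails pay for a union bound over all ways to delete $K\approx\frac1\eps\log\frac1\delta$ samples, provided $\kappa K\log N\ll1$. After we discard light outputs, the resulting $\binom NK$ distributions are nearly equal pointwise. Correlated sampling then draws the same output from all of them. A value that survives every deletion of $K$ samples can be released privately.

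\paragraph{The converse:}
A private algorithm has information density $O(1+\eps^2n)$ with high probability, but its mutual information can be infinite when $\delta>0$. We repair this by checking on fresh samples that the output is heavy. The same one-sample estimate shows that this check rarely rejects.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. The letters $C,c$ denote positive absolute constants that may change between occurrences, and $C_\eta$ may depend on $\eta$. Datasets are matrices whose rows are samples, and $x_T$ consists of the rows indexed by $T$. We assume that $\Omega$ contains a symbol $\bot$ that is never acceptable. Throughout, $0<\eps\le1$, $0<\delta\le1/2$ and $0<\eta\le1/3$.

\paragraph{Information density:}
Write $M_x$ for the output distribution of $M$ on $x$, and $Q_P=\BE_{X\sim P^n}M_X$. For $X\sim P^n$ and $\omega\sim M_X$, let
\[\gamma_P(M,L)=\BP\big[M_X(\omega)>e^LQ_P(\omega)\big].\]
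The variable $\log(M_X(\omega)/Q_P(\omega))$ has mean $I(X;M(X))$, and its negative part has mean at most $1/e$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\gamma_P(M,L)\le\frac{I(X;M(X))+1}{L}.
\end{equation}

\paragraph{Correlated sampling:}
Let $W=(W_\omega)_{\omega\in\Omega}$ be independent rate-one exponential variables, called \emph{clocks}. For a summable $u:\Omega\to[0,\infty)$, let $\win_W(u)$ be the minimizer of $W_\omega/u(\omega)$, or $\bot$ if $u=0$ or there is no unique minimizer. For $u\ne0$, the winner has law $u/\|u\|_1$ and the minimum is exponential with rate $\|u\|_1$. For a finite family $(u_T)$ with pointwise minimum $u^-$ and maximum $u^+\neq0$,
\begin{equation}\label{eq:agree}
\BP\big[\win_W(u_T)=\omega\text{ for all }T\big]\ge\frac{u^-(\omega)}{\|u^+\|_1}.
\end{equation}
Indeed, it suffices that $\omega$ wins for the vector equal to $u^-$ at $\omega$ and to $u^+$ elsewhere.

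Given $M$, put $f_W(x)=\win_W(M_x)$ and $p_W(\omega)=\BP_{X\sim P^n}[f_W(X)=\omega]$. Then $\BE p_W=Q_P$.

\begin{lemma}\label{lem:heavy}
For every $\tau>0$, we have $\BE\sum_\omega\min\{p_W(\omega),\tau\}\le\gamma_P(M,L)+\eta+\tau e^L\log\frac1\eta$.
\end{lemma}
\begin{proof}
Let $t=\log\frac1\eta$ and $A=\{\omega:W_\omega\le te^LQ_P(\omega)\}$, so that $\BE|A|\le te^L$. Let $\omega=f_W(X)$. Except with probability $\eta+\gamma_P(M,L)$, we have $W_\omega\le tM_X(\omega)\le te^LQ_P(\omega)$, and so $\omega\in A$. The sum in the statement is at most $\tau|A|+p_W(\Omega\setminus A)$.
\end{proof}

\paragraph{Stable release:}
The next lemma is standard, and is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:release}
Let $K=\lceil4+\frac4\eps\log\frac1{\eta\delta}\rceil<N$, and let $h$ map datasets of size $N-K$ to $\Omega$. There is an $(\eps,\delta)$-DP algorithm on datasets $x$ of size $N$ such that, whenever $h(x_T)=\omega$ for all $T\subset[N]$ of size $N-K$, it outputs $\omega$ with probability at least $1-\eta$.
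\end{lemma}

\paragraph{Scrambles:}
Let $\BO_m$ be the group of $m\times m$ orthogonal matrices $O$ with $O\one=\one$. The \emph{scramble} of $x\in\BR^{m\times d}$ is $Z=Ox$, where $O$ is Haar distributed in $\BO_m$. It has three properties.
\begin{enumerate}
\item[(S1)] If $P$ is Gaussian and $X\sim P^m$, then the scramble of $X$ has law $P^m$.
\item[(S2)] The rows of $Z$ are exchangeable. Scrambling any possible value of $Z$ gives the law of $Z$.
\item[(S3)] Conditioned on some rows of $Z$, the other rows are distributed as the scramble of a fixed matrix.
\end{enumerate}
For (S1), write $X=\one\mu^\top+G\Sigma^{1/2}$ with $G$ standard Gaussian. Property (S2) is invariance of Haar measure. For (S3), the conditioning determines $z^\top\one$ and $z^\top z$ for the remaining $r$-row block $z$. The group $\BO_r$ acts transitively on matrices with these values, and preserves the conditional law.

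For a bounded function $F$ of $n$ rows and a matrix $x$ with $m\ge n$ rows, define $F_m(x)=\BE F(Z_{[n]})$, where $Z$ is the scramble of $x$. If $Z$ is a scramble with $N\ge m$ rows, then (S2) and (S3) give
\begin{equation}\label{eq:mart}
\BE\big[F(Z_{[n]})\mid Z_{m+1},\dots,Z_N\big]=F_m(Z_{[m]}).
\end{equation}

A \emph{density} of a row is a nonnegative function of that row with mean $1$. The following lemma says that two rows are nearly independent. It is the only geometric input to our argument, and we prove it in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:two}
Let $Z$ be the scramble of a matrix with $r$ rows, and let $h\le e^a$ be a density of $Z_1$, where $a\ge1$. If $p\ge2$ and $ap\le cr$, then $\big\|\BE[h(Z_1)\mid Z_2]-1\big\|_p\le Cap/r$.
\end{lemma}

\section{Deleting Samples from a Scramble}\label{sec:delete}

In this section $L\ge1$, and $F$ is a measurable function of $n$ rows with values in $[e^{-L},1]$. The matrix $x$ is fixed and arbitrary. We first delete one row.

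\begin{lemma}\label{lem:one}
There are constants $C_2,c_2>0$ with $C_2c_2\le1/2$ for which the following holds. Let $Z$ be the scramble of a matrix $x$ with $m\ge32n$ rows, and put
\[g=\frac{F_{m-1}(Z_{[m-1]})}{F_m(x)},\qquad\kappa=\frac{\sqrt{nL}+L}{m}.\]
Then $\BE\big[(1+g)\,\BI\{|g-1|>C_2a\kappa\}\big]\le7e^{-a}$ for all $1\le a\le c_2/\kappa$.
\end{lemma}

\begin{proof}
Let $\phi=F(Z_{[n]})/F_m(x)$, so that $\BE\phi=1$ and $\phi\le e^L$. By~\eqref{eq:mart}, $g=\BE[\phi\mid Z_m]$. We claim that every density $h\le e^{2a}$ of $Z_m$ satisfies
\begin{equation}\label{eq:test}
|\BE[gh]-1|\le C_2a\kappa.
\end{equation}

Fix an even integer $p\in[L+1,4L]$. For $0\le t\le n$, let $Y_t=\BE[\frac{1+h}2\mid Z_1,\dots,Z_t]$, so that $Y_0=1$ and $Y_t\ge1/2$. Given $Z_1,\dots,Z_t$, the other rows form a scramble with at least $m/2$ rows, and $(1+h)/(2Y_t)\le e^{3a}$ is a density of $Z_m$. Since $ap/m\le4c_2$, Lemma~\ref{lem:two} applies for small $c_2$. It gives, with $b=Ca/m$,
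\[\BE\big[|Y_{t+1}-Y_t|^j\mid Z_1,\dots,Z_t\big]\le(jbY_t)^j\qquad(2\le j\le p).\]
Put $U_t^2=16e^2b^2(p^2+tp)$. Then $U_n\le Ca\kappa\le1$ for small $c_2$. We show by induction that $\|Y_t-1\|_p\le U_t$. If this holds at $t$, then $\|Y_t\|_p\le2$. Expand $(Y_{t+1}-1)^p$ in powers of the martingale increment. The linear term has mean zero. Using H\"older's inequality, $\binom pjj^j\le(ep)^j$ and $2epb/U_t\le1/2$, we get
\[
\BE(Y_{t+1}-1)^p\le U_t^p+\sum_{j=2}^p\binom pjU_t^{p-j}(2jb)^j\le U_t^p\Big(1+\frac{8e^2p^2b^2}{U_t^2}\Big).
\]
Raising this to the power $2/p$ gives $\|Y_{t+1}-1\|_p^2\le U_t^2+16e^2pb^2=U_{t+1}^2$, which completes the induction. With $p'$ conjugate to $p$, we have $\|\phi\|_{p'}\le e^{L/p}\le e$. Therefore
\[|\BE[gh]-1|=2\,\big|\BE[\phi\,(Y_n-1)]\big|\le2eU_n,\]
which proves~\eqref{eq:test}.

Each of the events $\{\pm(g-1)>C_2a\kappa\}$ has probability below $e^{-a}$, since otherwise its normalized indicator would violate~\eqref{eq:test}. So their union $B$ has $\BP(B)\le2e^{-a}$. Now apply~\eqref{eq:test} to $h=(1+e^a\BI_B)/(1+e^a\BP(B))$. This gives $(1+e^a\BE[g\BI_B])/3\le2$, so $\BE[g\BI_B]\le5e^{-a}$.
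\end{proof}

Next we delete $K$ rows. The factor $1+\rho$ below will let us sum over exponentially many outputs.

\begin{proposition}\label{prop:delete}
Let $Z$ be the scramble of a matrix $x$ with $N\ge64n$ rows. Suppose that $1\le K\le a$ and $N\ge Ca(\sqrt{nL}+L)/\eta$ for a large enough $C$. For every $T\subset[N]$ of size $N-K$, the ratio $\rho=F_{N-K}(Z_T)/F_N(x)$ satisfies
\[\BE\big[(1+\rho)\,\BI\{|\rho-1|>\eta\}\big]\le e^{-a}.\]
\end{proposition}

\begin{proof}
By exchangeability we take $T=[N-K]$. Put $\kappa=(\sqrt{nL}+L)/N$, and note that $K\le N/32$. Reveal the rows $Z_N,Z_{N-1},\dots$ in this order. By~\eqref{eq:mart},
\[\rho=\prod_{m=N-K+1}^Ng_m,\qquad g_m=\frac{F_{m-1}(Z_{[m-1]})}{F_m(Z_{[m]})},\]
where $g_m$ is known once $Z_m$ is revealed and has conditional mean $1$. Let $\BP'$ have density $\rho$ with respect to $\BP$. Under $\BP'$, the conditional law of $Z_m$ is reweighted by $g_m$.

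Put $\xi_m=|g_m-1|/(2C_2\kappa)$ and $b_0=c_2/(2\kappa)\ge10a$. By (S3) and Lemma~\ref{lem:one}, under both $\BP$ and $\BP'$, the conditional probability that $\xi_m>b$ is at most $7e^{-b}$ for $0\le b\le b_0$. Hence $\exp(\min\{\xi_m,b_0\}/2)$ has conditional mean at most $8$. Under either measure, the event $\sum_m\min\{\xi_m,b_0\}\ge10a$ thus has probability at most $8^Ke^{-5a}\le e^{-a}/2$.

Outside this event no $\xi_m$ reaches $b_0$, so $\sum_m|g_m-1|\le20C_2a\kappa\le\eta/2$. Then $|\rho-1|\le e^{\eta/2}-1\le\eta$.
\end{proof}

\section{Upper Bound: From Low Information to Privacy}\label{sec:upper}

The following theorem, together with~\eqref{eq:markov}, is the formal version of Theorem~\ref{thm:sim-informal}.

\begin{theorem}\label{thm:sim}
Let $M$ be an $n$-sample algorithm, let $L\ge1$, and put $R=\frac{\sqrt{nL}+L}\eps\log\frac2\delta$. For every $N\ge C_\eta(n+R\log R)$, there is an $(\eps,\delta)$-DP algorithm $\tilde M$ on $N$ samples with the following property. For every Gaussian $P$, the output distributions of $\tilde M$ on $P^N$ and of $M$ on $P^n$ are within total variation distance $\gamma_P(M,L)+9\eta$.
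\end{theorem}

\subsection{The algorithm}

Let $K$ be as in Lemma~\ref{lem:release}, and let $\tau=\eta^2e^{-L}/7$. Draw two independent families of clocks $W,W'$. For a matrix $y$ with at least $n$ rows, let $q_y$ be the law of $f_W(Z_{[n]})$, where $Z$ is the scramble of $y$ and $W$ is fixed. For $y$ with $N-K$ rows, define
\[h(y)=\win_{W'}\big((q_y-6\tau)_+\big).\]
The algorithm $\tilde M$ applies Lemma~\ref{lem:release} to $h$. It is $(\eps,\delta)$-DP for each value of the clocks, and hence $(\eps,\delta)$-DP.

\subsection{Accuracy}

\begin{lemma}\label{lem:pointwise}
Fix $W$ and a matrix $x$ with $N$ rows. Let $q=q_x$, and let $\tilde q$ be the output distribution of $\tilde M$ on the scramble of $x$. Then
\[\sum_\omega\big(q(\omega)-\tilde q(\omega)\big)_+\le7\eta+\sum_\omega\min\{q(\omega),7\tau\}.\]
\end{lemma}

\begin{proof}
Let $Z$ be the scramble of $x$, and let $T$ range over subsets of $[N]$ of size $N-K$. Put $a=K\log N+\log\frac1\eta$, so that $\binom NKe^{-a}\le\eta$. For $B\subseteq\Omega$, consider $F=(\BI\{f_W\in B\}+\tau)/(1+\tau)$. Its values lie in $[e^{-L'},1]$ with $L'=\log\frac2\tau\le C_\eta L$. Our assumption gives $N\ge Ca(\sqrt{nL'}+L')/\eta$, so Proposition~\ref{prop:delete} applies. Call $(T,B)$ \emph{bad} if
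\[\Big|\frac{q_{Z_T}(B)+\tau}{q(B)+\tau}-1\Big|>\eta.\]
The proposition says that
\begin{equation}\label{eq:bad}
\BP[(T,B)\text{ is bad}]\le e^{-a},\qquad
\BE\big[(q_{Z_T}(B)+\tau)\,\BI\{(T,B)\text{ is bad}\}\big]\le e^{-a}(q(B)+\tau).
\end{equation}
Let $u_T=(q_{Z_T}-6\tau)_+$, with pointwise minimum $u^-$ and maximum $u^+$ over $T$.

\emph{The minimum is large.} Fix $\omega$. With probability at least $1-\eta$, no pair $(T,\{\omega\})$ is bad, and then $u^-(\omega)\ge((1-\eta)q(\omega)-7\tau)_+$. Hence
\begin{equation}\label{eq:min}
\BE u^-(\omega)\ge(1-2\eta)q(\omega)-\min\{q(\omega),7\tau\}.
\end{equation}

\emph{The maximum is small.} Partition $\Omega$ into cells as follows. Each $\omega$ with $q(\omega)>\tau$ is its own cell. The other outputs are grouped greedily into \emph{light} cells of $q$-mass at most $2\tau$, all but one of which have mass above $\tau$. There are at most $1+1/\tau$ cells in total, so $\sum_B(q(B)+\tau)\le3$.

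Suppose that $(T,B)$ is not bad. If $B$ is light, then $q_{Z_T}(B)\le6\tau$, so $u_T$ vanishes on $B$. Otherwise $B=\{\omega\}$ and $u_T(\omega)\le(1+\eta)q(\omega)$. It follows that
\[\|u^+\|_1\le1+\eta+\sum_T\sum_Bq_{Z_T}(B)\,\BI\{(T,B)\text{ is bad}\}.\]
By~\eqref{eq:bad}, we obtain
\begin{equation}\label{eq:max}
\BE(\|u^+\|_1-1)_+\le\eta+3\tbinom NKe^{-a}\le4\eta.
\end{equation}

\emph{Conclusion.} By~\eqref{eq:agree}, Lemma~\ref{lem:release} and the inequality $1/s\ge1-(s-1)_+$,
\[\tilde q(\omega)\ge\BE u^-(\omega)-\BE\big[u^-(\omega)\big(\eta+(\|u^+\|_1-1)_+\big)\big].\]
Since $\|u^-\|_1\le1$, \eqref{eq:max} shows that the subtracted terms sum over $\omega$ to at most $5\eta$. Combining this with~\eqref{eq:min} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Average Lemma~\ref{lem:pointwise} over $W$ and $x=X\sim P^N$. By (S1), the average of $\tilde q$ is the output distribution of $\tilde M$ on $P^N$. Also $\BE_Xq_X=p_W$, whose average is $Q_P$. By Jensen's inequality and Lemma~\ref{lem:heavy}, the total variation distance is at most
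\[7\eta+\BE\sum_\omega\min\{p_W(\omega),7\tau\}\le8\eta+\gamma_P(M,L)+\eta^2\log\tfrac1\eta\le\gamma_P(M,L)+9\eta.\qedhere\]
\end{proof}

\section{Lower Bound: From Privacy to Low Information}\label{sec:lower}

\subsection{Privacy bounds the information density}

This step holds for every data distribution.

\begin{lemma}\label{lem:dp-info}
Let $M$ be an $(\eps,\delta)$-DP algorithm on $n$ samples, with $\delta\le\eta/n$. Then $\gamma_P(M,L)\le4\eta$ for every $P$, where $L=C_\eta(1+\eps^2n)$.
\end{lemma}

\begin{proof}
Let $Q_i=\BE[M_X\mid X_1,\dots,X_i]$ and $r_i=Q_i(\omega)/Q_{i-1}(\omega)$, where $\omega\sim M_X$. Then $\prod_ir_i=M_X(\omega)/Q_P(\omega)$. By privacy and averaging, $Q_i$ and $Q_{i-1}$ satisfy the $(\eps,\delta)$ inequality in both directions. Applying it to the set $S=\{r_i>2e\}$ gives $Q_i(S)\le Q_i(S)/2+\delta$, so $\BP[r_i>2e]\le2\delta$.

Let $\tilde r_i=r_i\BI\{r_i\le2e\}$. Given $\omega,X_1,\dots,X_{i-1}$, the law of $X_i$ is $r_i\,dP$. Since $\int\tilde r_i\,dP\le1$, the conditional mean of $\tilde r_i$ is
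\[\int\tilde r_i^2\,dP\le1+V_i,\qquad\text{where }V_i=\int(\tilde r_i-1)^2\,dP.\]
Hence $\BE\prod_i\tilde r_i/(1+V_i)\le1$. Pointwise, we have
\[(\tilde r_i-1)^2\le8\eps^2+11\big[(r_i-e^\eps)_++(e^{-\eps}-r_i)_+\big].\]
By privacy, each positive part has mean at most $\delta$ when $\omega\sim Q_{i-1}$. So $\BE V_i\le8\eps^2+22\delta$.

Now apply Markov's inequality to $\prod_i\tilde r_i/(1+V_i)$ and to $\sum_iV_i$. With probability at least $1-2\eta-2n\delta$, we get $\prod_ir_i\le\eta^{-1}\exp(n(8\eps^2+22\delta)/\eta)$.
\end{proof}

\subsection{From information density to mutual information}

We first show that the scrambled estimate of a probability is rarely far too small.

\begin{lemma}\label{lem:collapse}
Let $F$ be a function of $n$ rows with values in $[e^{-L},1]$, where $L\ge2$. Let $P$ be Gaussian, let $N\ge C(n+(\sqrt{nL}+L)\log L)$, and let $X\sim P^N$. Then $y=F_N(X)/\BE F(X_{[n]})$ satisfies
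\[\BE[y-1-\log y]\le C(nL+L^2)/N.\]
\end{lemma}

\begin{proof}
Let $s_m=\BE\log F_m(X)$ for $X\sim P^m$. For $m>N$, take $g$ and $\kappa=\kappa_m$ as in Lemma~\ref{lem:one}, with $x=X$. By (S1),
\[s_m-s_{m-1}=\BE[-\log g]=\BE[g-1-\log g].\]
Where $|g-1|\le C_2c_2\le1/2$, the last integrand is at most $(g-1)^2$. Integrating the tail bound of Lemma~\ref{lem:one} shows that this region contributes at most $C\kappa_m^2$. Elsewhere the integrand is at most $L(1+g)$, which contributes at most $7Le^{-c_2/\kappa_m}$. This is at most $\kappa_m^2$, because $1/\kappa_m\ge C\log L$. Summing over $m>N$ gives $s_m-s_N\le C(nL+L^2)/N$ for all $m>N$.

Finally, $F_m(X)$ is the conditional expectation of the average of $F$ over $\lfloor m/n\rfloor$ disjoint blocks of the scramble. These blocks are i.i.d., so the variance of $F_m(X)$ tends to zero, and $s_m\to\log\BE F(X_{[n]})$. Since $\BE y=1$, the lemma follows.
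\end{proof}

\begin{proposition}\label{prop:purify}
Suppose that an $n$-sample algorithm $M$ has error $\beta$ on a Gaussian task, and that $\gamma_P(M,L)\le\gamma$ for all $P\in\cP$, where $L\ge1$. Then $\sI_{\beta+\gamma+3\eta}(n')\le C_\eta L$ for some $n'\le C_\eta(n+(\sqrt{nL}+L)\log2L)$.
\end{proposition}

\begin{proof}
Put $\ell=L+2\log\frac1\eta\ge3$ and $N=\lceil C_\eta(n+(\sqrt{n\ell}+\ell)\log\ell)\rceil$. The new algorithm takes $X\sim P^n$ and an independent $X'\sim P^N$, draws clocks $W$, and computes $\omega=f_W(X)$. It outputs $\omega$ if $q_{X'}(\omega)\ge e^{-3\ell}$, and $\bot$ otherwise. Here $q$ is as in Section~\ref{sec:upper}.

\emph{Error.} By Lemma~\ref{lem:heavy} with $\tau=e^{-\ell}$, we have $p_W(\omega)>e^{-\ell}$ except with probability $\gamma+2\eta$. Fix such $W$ and $\omega$, and apply Lemma~\ref{lem:collapse} to $F=\max\{\BI\{f_W=\omega\},e^{-3\ell}\}$ and $X'$. If $y>e^{-\ell}$, then $q_{X'}(\omega)\ge e^{-2\ell}-e^{-3\ell}\ge e^{-3\ell}$, and the check passes. The function $y-1-\log y$ is nonnegative, and is at least $\ell-1$ when $y\le e^{-\ell}$. So the check fails with probability at most $C(n+\ell)/N\le\eta$.

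\emph{Information.} Fix $W$, and let $p'$ be the output distribution. By Markov's inequality, $p'(\omega)\le e^{3\ell}p_W(\omega)^2$ for $\omega\ne\bot$. By Jensen's inequality, the entropy of $p'$ is at most
\[2\log\sum_\omega\sqrt{p'(\omega)}\le2\log(1+e^{3\ell/2})\le3\ell+2.\]
Since $W$ is independent of the data, the mutual information is at most the entropy of the output given $W$.
\end{proof}

\section{The Characterization}\label{sec:char}

\begin{theorem}\label{thm:main}
Let $0<\beta<\beta'<1$. There is a constant $C$, depending only on $\beta'-\beta$, such that the following hold for every Gaussian task and all $0<\eps\le1$ and $0<\delta\le1/2$.
\begin{enumerate}
\item[(a)] $\sN_{\beta'}(\eps,\delta)\le CH\log H$, where $H=\Lambda_\beta(\eps)\log\frac2\delta$.
\item[(b)] If $n=\sN_\beta(\eps,\delta)$ and $\delta\le\frac1{Cn}$, then $\Lambda_{\beta'}(\eps)\le C(n\log2n+\eps^{-2})$.
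\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta=(\beta'-\beta)/11$. For (a), we may assume $\Lambda_\beta(\eps)<\infty$. Choose an $n$-sample algorithm $M$ with error $\beta$ and mutual information at most $J$ under every $P\in\cP$, where $n+(1+J)/\eps^2\le2\Lambda_\beta(\eps)$. Put $L=(1+J)/\eta$, so that $\gamma_P(M,L)\le\eta$ by~\eqref{eq:markov}. Since $\sqrt{nL}/\eps\le n+L/\eps^2$, Theorem~\ref{thm:sim} applies with $R\le C_\eta H$. It increases the error by at most $10\eta$.

For (b), apply Lemma~\ref{lem:dp-info} and then Proposition~\ref{prop:purify}, with $L=C_\eta(1+\eps^2n)\le 2C_\eta n$. This gives $\sI_{\beta'}(n')\le C(1+\eps^2n)$ for some $n'\le Cn\log2n$.
\end{proof}

The proof used only (S1)--(S3) and Lemma~\ref{lem:two}, so it extends to the other classical setting for fingerprinting.

\begin{theorem}\label{thm:product}
Theorems~\ref{thm:sim} and~\ref{thm:main} also hold for product distributions on $\{0,1\}^d$ with all marginals in $[1/4,3/4]$, with two changes. An additive $C\log2d$ appears in each sample bound, and $9\eta$ becomes $10\eta$ in Theorem~\ref{thm:sim}.
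\end{theorem}

\begin{proof}
Scramble a binary matrix by permuting each column independently and uniformly. Properties (S1)--(S3) are immediate. Appendix~\ref{sec:app} proves Lemma~\ref{lem:two} for this scramble whenever all column means lie in $[1/16,15/16]$.

Call a matrix \emph{regular} if its column means lie in $[1/8,7/8]$. Starting from an $m$-row matrix, Section~\ref{sec:delete} invokes Lemma~\ref{lem:two} only after removing at most $m/16$ rows in total. So Lemmas~\ref{lem:one} and~\ref{lem:pointwise} and Proposition~\ref{prop:delete} hold for regular $x$.

By Hoeffding's inequality, $X\sim P^m$ is irregular with probability at most $2de^{-m/32}$. This is at most $\min\{\eta,m^{-2}\}$ once $m\ge C_\eta\log2d$. Irregular inputs therefore add at most $\eta$ to the distance in Theorem~\ref{thm:sim}. In Lemma~\ref{lem:collapse}, they add at most $L/m^2\le\kappa_m^2$ to $s_m-s_{m-1}$. Nothing else changes.
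\end{proof}

\section{Applications}\label{sec:apps}

All tasks in this section are Gaussian.

\subsection{Average-case privacy}

Let $X^{(i)}$ be $X\sim P^n$ with its $i$th sample redrawn from $P$. The hypothesis below is on-average KL privacy~\cite{WLF16}, required only within the model.

\begin{corollary}
Suppose that $M$ has error $\beta$ and $\frac1n\sum_i\BE\,\mathrm{KL}(M_X\|M_{X^{(i)}})\le\eps^2$ for all $P\in\cP$. Then $\sN_{\beta'}(\eps,\delta)=\tilde O(n+\eps^{-2})$ for every fixed $\beta'>\beta$.
\end{corollary}
\begin{proof}
By independence of the samples and convexity of KL divergence,
\[I(X;M(X))\le\sum_iI(X_i;M(X)\mid X_{-i})\le\eps^2n.\]
So $\Lambda_\beta(\eps)\le2n+\eps^{-2}$, and Theorem~\ref{thm:main}(a) applies.
\end{proof}

\subsection{Exact recovery and convex constraints}

\begin{corollary}\label{cor:list}
Let $k\ge1$. Suppose that for each $P\in\cP$ there is a set $A_P\subseteq G_P$ of size at most $e^k$ that contains the output of an $n$-sample algorithm $M$ with probability at least $0.9$. Then $\sN_{1/3}(\eps,\delta)\le O(n)+\tilde O((\sqrt{nk}+k)/\eps)$.
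\end{corollary}
\begin{proof}
If $M_X(\omega)>e^LQ_P(\omega)$, then $Q_P(\omega)<e^{-L}$. So $\gamma_P(M,k+5)\le0.1+e^{-5}$. Apply Theorem~\ref{thm:sim} with $\eta=0.01$.
\end{proof}

The set $A_P$ is unknown to the algorithm. For instance, a Gaussian graphical model of degree $\Delta$ with partial correlations at least $\lambda$ in magnitude on its edges can be recovered from $n=O(\Delta\lambda^{-2}\log d)$ samples, whatever its condition number~\cite{MVL20}. Privacy therefore costs only $\tilde O(\sqrt n/\eps)$ more samples, beyond a constant factor.

\begin{corollary}
For all large $d$ there is a convex set $\Theta$ in the unit ball of $\BR^d$ with the following property. Estimating $\theta\in\Theta$ to distance $1/2$ from samples of $\cN(\theta,I)$ needs $\Omega(d/\eps)$ samples under $(\eps,0)$-DP, but only $O(d)+\tilde O(\sqrt d/\eps)$ samples under $(\eps,\delta)$-DP.
\end{corollary}
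\begin{proof}
Let $\xi=1/100$, and let $\Theta$ be the convex hull of $e^{cd}$ unit vectors $v_i$ with $|\langle v_i,v_j\rangle|\le\xi$ for $i\neq j$. These vectors are more than $1$ apart. Group privacy on $N$ samples gives $\frac23e^{cd}e^{-\eps N}\le1$, which is the lower bound.

Write $\theta=\sum_iw_iv_i$ as a convex combination. With $O(d)$ samples, $\|\bar X-\theta\|\le\xi$ with probability $0.9$, and then $|\langle\bar X,v_i\rangle-w_i|\le2\xi$ for all $i$. Round $(\langle\bar X,v_i\rangle-2\xi)_+$ down to a multiple $\tilde w_i$ of $\xi$, and output $\sum_i\tilde w_iv_i$. We have $0\le w_i-\tilde w_i\le\min\{w_i,5\xi\}$, so the squared error is at most $5\xi+\xi<1/4$. There are at most $\prod_i(1+\lfloor w_i/\xi\rfloor)\le2^{100}$ possible vectors $\tilde w$. Corollary~\ref{cor:list} finishes the proof.
\end{proof}

At $\eps=d^{-1/2}$ the two costs are $\Omega(d^{3/2})$ and $\tilde O(d)$.

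\subsection{Estimating many quadratic functionals}

Each sample now consists of $k$ independent blocks $\cN(\theta_j,I_D)$ with $\|\theta_j\|\le1$. The goal is to output $\omega$ with $\frac1k\sum_j(\omega_j-\|\theta_j\|^2)^2\le\alpha^2$, where $\alpha\le1/40$. The case $k=1$ is closely related to private mean testing~\cite{Nar22}.

\begin{corollary}
For every fixed $\beta\le1/10$, this task has
\[\Lambda_\beta(\eps)=\Theta\Big(\frac1{\alpha^2}+\frac{\sqrt D}\alpha+\frac{\sqrt k}{\alpha\eps}+\frac{(kD)^{1/3}}{(\alpha\eps)^{2/3}}+\frac1{\eps^2}\Big).\]
By Theorem~\ref{thm:main}, this is also $\sN_{1/20}(\eps,\delta)+\eps^{-2}$ up to logarithmic factors, for $\delta$ as in that theorem.
\end{corollary}

\begin{proof}
Put $v=(D+n)/n^2$. It suffices to show that $\sI_\beta(n)=O(kv/\alpha^2)$ when $v/\alpha^2$ is a small enough constant or less, and that every algorithm with error $\beta$ has $v=O(\alpha^2)$ and information $\Omega(kv/\alpha^2)$.

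Let $T_j$ be $n$ times the squared norm of the empirical mean of block $j$. The estimate $(T_j-D)/n$ is unbiased, with variance at most $4v$. Add independent Gaussian noise of variance $\beta\alpha^2/4$ to each estimate, and round finely. If $v\le\beta\alpha^2/16$, the error is at most $\beta$ by Markov's inequality. The Gaussian channel bound gives information $O(kv/\alpha^2)$.

For the converse, let $w=20\alpha$. Draw $r_j=\|\theta_j\|^2$ uniformly from $[\frac12,\frac12+w]$ and the direction of $\theta_j$ uniformly, all independently. Clip each $\omega_j$ to this interval, reading $\bot$ as $\frac12$. Then $\sum_j\BE|\omega_j-r_j|\le k(\alpha+\beta w)$, and so
\[\sum_j\Cov(\omega_j,r_j)\ge k\Big(\frac{w^2}{12}-\frac w2(\alpha+\beta w)\Big)\ge\frac{kw^2}{120}.\]
Let $g_j(r)=\BE[\omega_j\mid r_j=r]$. Integration by parts gives $\Cov(\omega_j,r_j)\le\frac{w^2}8\BE|g_j'(r_j)|$. Thus $\sum_j\BE|g_j'(r_j)|\ge k/15$.

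Under this prior $T_j$ is sufficient for $r_j$, so $g_j(r)=\BE_r[h_j(T_j)]$ for $h_j(T_j)=\BE[\omega_j\mid T_j]$. Given $r_j=r$, the variable $T_j$ is $\chi^2_\nu$, where $\nu=D+2\,\mathrm{Poisson}(nr/2)$. The density ratio of $\chi^2_{\nu+2}$ to $\chi^2_\nu$ at $t$ is $t/\nu$. Differentiating the Poisson weights therefore gives $g_j'(r)=\frac n2\BE_r[h_j(T_j)(T_j/\nu-1)]$. The factor $T_j/\nu-1$ has mean zero and variance $\BE[2/\nu]\le10/(D+n)$. Hence
\[|g_j'(r)|\le2\sqrt{\Var_r(h_j)/v}.\]
Since $\Var_r(h_j)\le w^2$, we get $v=O(\alpha^2)$. Moreover, Pinsker's inequality gives $\BE\Var_{r_j}(h_j)\le w^2I(T_j;\omega_j\mid r_j)$. Given $r_j$, the variable $T_j$ is independent of $\theta$, and given $\theta$ the $T_j$ are independent. So $\sum_jI(T_j;\omega_j\mid r_j)\le I(X;\omega\mid\theta)$. By Cauchy--Schwarz, $k/15\le2w\sqrt{k\,I(X;\omega\mid\theta)/v}$, which is the required bound.
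\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:app}

\subsection{Stable release}

\begin{proof}[Proof of Lemma~\ref{lem:release}]
Call $A\subseteq[N]$ with $|A|\ge N-K$ \emph{unanimous} if $h(x_T)$ takes the same value for all $T\subseteq A$ of size $N-K$. Let $\Delta(x)\le K$ be the least value of $N-|A|$ over unanimous sets $A$. If $\Delta(x)<K/2$ and $\Delta(x)+\mathrm{Lap}(1/\eps)\le K/4$, output the value of a largest unanimous set. Otherwise output $\bot$. When $\Delta(x)=0$, the value is released with probability $1-\frac12e^{-\eps K/4}\ge1-\eta$.

Let $x,x'$ differ in row $i$. If a set of size above $N-K$ is unanimous for $x$, then removing $i$ from it leaves a set unanimous for $x'$. Hence $|\Delta(x)-\Delta(x')|\le1$.

If both values of $\Delta$ are below $K/2$, then largest unanimous sets for $x$ and $x'$ share at least $N-K$ indices other than $i$. They therefore have the same value, and the Laplace mechanism gives $(\eps,0)$-privacy. Otherwise both values of $\Delta$ are at least $K/2-1$. Each run then outputs $\bot$ except with probability $\frac12e^{-\eps(K/4-1)}\le\delta$.
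\end{proof}

\subsection{Two rows are nearly independent}

We treat both kinds of scramble together. Put $s=r-1$. The hypothesis of Lemma~\ref{lem:two} lets us assume that $r$ is large. In both cases, we can view functions of a row as elements of an $L^2$ space with an orthogonal decomposition $\bigoplus_{k\ge0}\mathcal H_k$, where $\mathcal H_0$ consists of the constants and the following hold.
\begin{enumerate}
\item[(i)] Taking the conditional expectation of one row given another acts on $\mathcal H_k$ as a scalar $\lambda_k$. Moreover, $|\lambda_1|=1/s$, and $|\lambda_k|\le(9j/s)^{j/2}$ for $2\le j\le k$.
\item[(ii)] $\|H\|_q\le(Cq)^{k/2}\|H\|_2$ for all $H\in\mathcal H_k$ and $q\ge2$.
\end{enumerate}

For the orthogonal scramble, the $i$th row of $O$ is $\one/r+\sqrt{1-1/r}\,u_i$, where $u_i$ is a unit vector in $\one^\perp\cong\BR^s$. The row $Z_i$ is a function of $u_i$. The pair $(u_1,u_2)$ is rotation invariant, with inner product $t=-1/s$. Take $\mathcal H_k$ to be the spherical harmonics of degree $k$. The bound $\|H\|_q\le(q-1)^{k/2}\|H\|_2$ of~\cite{Duo87,Bec92} gives (ii). By the Funk--Hecke formula and Laplace's integral~\cite{Mul66},
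\[\lambda_k=\BE\big(t+\mathrm i\sqrt{1-t^2}\,Y\big)^k,\]
where $Y$ is a coordinate of a uniform point on the unit sphere of $\BR^{s-1}$. The base has modulus at most $\min\{1,|t|+|Y|\}$, and $\|Y\|_j\le\sqrt{j/(s-1)}$. This gives (i).

For the binary scramble, the columns are independent, and two entries of one column have correlation $-1/s$. Take $\mathcal H_k$ to be the degree-$k$ part of the biased Fourier expansion, so that $\lambda_k=(-1/s)^k$. When the column means lie in $[1/16,15/16]$, hypercontractivity gives $\|H\|_q\le(16(q-1))^{k/2}\|H\|_2$~\cite[Chapter~10]{OD14}.

\begin{proof}[Proof of Lemma~\ref{lem:two}]
We first show that there are constants $c_1,C_1>0$ such that, for densities $h\le e^a$ and $g\le e^b$ with $1\le a,b\le c_1r$,
\begin{equation}\label{eq:bilinear}
\big|\BE[h(Z_1)g(Z_2)]-1\big|\le\psi(b):=\frac{C_1ab}r\,e^{C_1ab/r}.
\end{equation}
Let $h_k,g_k$ be the components in $\mathcal H_k$. The left side is at most $\sum_{k\ge1}|\lambda_k|\|h_k\|_2\|g_k\|_2$. By H\"older's inequality and (ii),
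\[\|h_k\|_2^2=\langle h,h_k\rangle\le e^{a/q}(Cq)^{k/2}\|h_k\|_2.\]
Taking $q=2+a/k$ gives $\|h_k\|_2\le(C(1+a/k))^{k/2}$, and similarly for $g_k$. The term $k=1$ is thus at most $Cab/r$. For $k\ge2$, the $k$th term is at most
\[\Big(C\,\frac{k+a+b}r+C\,\frac{ab}{kr}\Big)^{k/2}\le x_k^{k/2}+(y/k)^{k/2},\qquad x_k=\frac{2C(k+a+b)}r,\quad y=\frac{2Cab}r.\]
Let $k_0=\lfloor c_0r\rfloor$. Choose $c_0$ small, and then $c_1$ much smaller, so that $9k_0/s\le1/4$ and $x_k\le1/4$ for $k\le k_0$. Then
\[\sum_{k=2}^{k_0}x_k^{k/2}\le\sum_{k\ge2}x_k2^{2-k}\le\frac{Cab}r,
\qquad
\sum_{k\ge2}(y/k)^{k/2}\le y\sum_{j\ge0}\Big(\frac{y^j}{j!}\Big)^{1/2}\le Cye^y.\]
By (i) with $j=k_0$ and Cauchy--Schwarz, the terms with $k>k_0$ sum to at most $2^{-k_0}\|h\|_2\|g\|_2\le2^{-k_0}e^{c_1r}\le C/r$. This proves~\eqref{eq:bilinear}.

Now let $V=\BE[h(Z_1)\mid Z_2]-1$, so that $|V|\le e^a$. Testing~\eqref{eq:bilinear} on the normalized indicators of $\{\pm V>\psi(b)\}$ shows that
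\[\BP[|V|>\psi(b)]\le2e^{-b}\le e^{1-b}\qquad(1\le b\le c_1r).\]
Let $B-1$ be a rate-one exponential variable. Then
\[\BE|V|^p\le\BE\,\psi(B)^p+e^{ap}e^{1-c_1r}.\]
Suppose that $ap\le cr$ for a small enough $c$. The first term is at most $(C_1a/r)^p\,\BE[B^pe^{B/2}]\le(Cap/r)^p$. The second is at most $e^{1-c_1r/2}\le e\,(2p/(c_1r))^p$. Taking $p$th roots proves the lemma.
\end{proof}

\end{document}
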